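# Galois representations for $E_7$

Claude

*Autonomous unpublished manuscript*

**Résumé.** Nous attachons des représentations galoisiennes $\ell$-adiques à toute représentation automorphe d'un groupe adjoint de type $E_7$, compact à l'infini, sur un corps totalement réel.

**Abstract.** We attach $\ell$-adic Galois representations to every automorphic representation of an adjoint group of type $E_7$ over a totally real field that is compact at infinity. There is no hypothesis on the weight, the level or $\ell$. We give applications to the other forms of $E_7$ and to the existence of level-raising places.

*Contents.* 1. Introduction. 2. Notation. 3. Local preliminaries. 4. Sorites on the 56 weights. 5. The congruence relation. 6. Change of inner form and of weight. 7. Automorphic representations and Galois representations.

## 1. Introduction

Let $F$ be a totally real number field, and $G$ an adjoint group of type $E_7$ over $F$ that is compact at every real place. Its dual group $\hat G$ is simply connected. We view $\hat G$ inside $\mathrm{GL}_{56}$ through its minuscule representation and put $\tilde G=\mathbb G_m\cdot\hat G$.

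Fix a prime $\ell$ and an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_\ell$. If an automorphic representation $\pi$ is unramified at a finite place $v$, with residue field of order $q_v$, write $s_v(\pi)\in\hat G$ for its Satake parameter.

**Theorem 1.** *For every automorphic representation $\pi$ of $G$ there is a continuous semisimple representation*
$$\rho_\pi:\mathrm{Gal}(\bar F/F)\longrightarrow\tilde G(\overline{\mathbb Q}_\ell)$$
*such that, for almost all $v$, $\rho_\pi$ is unramified at $v$ and the semisimple part of $\rho_\pi(\mathrm{Frob}_v)$ is conjugate in $\tilde G$ to $q_v^{27/2}s_v(\pi)$.*

The proof also covers $\ell$-adic eigenforms (§7.1). A transfer between inner forms then gives:

**Corollary 2.** *Let $G_1$ be any adjoint group of type $E_7$ over $F$, for instance the split one. The conclusion of Theorem 1 holds for every cuspidal representation of $G_1$ that is a discrete series of regular weight at infinity and is Steinberg at some finite place.*

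Theorem 1 is the existence statement predicted by Gross [Gr], in the normalization of Buzzard and Gee [BuG]. Earlier constructions treat classical groups, their similitude groups, and $G_2$ by way of a theta lift (see [KS]). They rest on Shimura varieties of abelian type. Yun [Yu] produced Galois representations of type $E_7$, but not from a given automorphic form over a number field. We know of no earlier construction for general forms on $E_7$.

There are two obstacles. The first is the one that Taylor [Ta] met for $\mathrm{GL}_2$. When $[F:\mathbb Q]$ is even, $G$ can be split at every finite place. Any form that is Hermitian at one real place and compact at the others is then non-split at some finite place, so a level one $\pi$ should in general not transfer to it. Taylor's remedy was level raising modulo high powers of $\ell$. Bellaïche and Graftieaux [BG] carried it over to $\mathrm U(3)$ and to other groups of local rank one. Their supply of level-raising places comes from Galois representations, which here are what we want to construct.

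We add ramification above $\ell$ instead, following Emerton–Paškūnas [EP] and Fintzen–Shin [FiS]. We use a test function that is both positive and stable (Lemma 3.1.1). It allows us to transfer a dense set of forms without any analysis of endoscopic groups.

The second obstacle is that Shimura varieties of type $E_7$ have no known moduli interpretation. Integral models at large primes were constructed by Bakker–Shankar–Tsimerman [BST] and Madapusi–Youcis [MY]. Point counting formulas on them are announced in [MY] as forthcoming work of Lee and Madapusi. We need only the congruence relation, which we prove in §5. The argument adapts Bültel's use of special points [Bü] and the dimension counts of [BW] and [Le]. The relation gives only an inclusion between sets of eigenvalues. In §4 we recover a $\tilde G$-valued representation from this inclusion and the Hodge–Tate weights. Nekovář [Ne] combined the same two inputs to prove semisimplicity, in a setting where the Galois representation was already known.

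Theorem 1 yields the analogue for $E_7$ of [BG, Théorème 3].

**Corollary 3.** *Let $\pi$ be an automorphic representation of $G$ and let $n\ge1$. For a set of places $v$ of positive density, $q_v\equiv1\pmod{\ell^n}$ and the Hecke eigenvalues of $\pi_v$ are congruent modulo $\ell^n$ to those of the trivial representation.*

We do not prove local-global compatibility at the finitely many excluded places. These include the places above $\ell$, and we do not make the excluded set explicit.

## 2. Notation

**2.1. Fields.** $\mathrm{Frob}_v$ is the geometric Frobenius. For a finite set $S$ of finite places, $\Gamma_S$ is the Galois group of the maximal extension of $F$ unramified at the finite places outside $S$. We fix a real place $\tau$.

**2.2. Forms.** A *form* is an adjoint group of type $E_7$ over $F$. Every form is an inner form of the split group $G^*$. Given a form and a finite place $u$, there is another form with arbitrarily prescribed real components that agrees with the first at all finite places other than $u$ [Ko1, Prop. 2.6]. We identify their groups of finite adelic points away from $u$.

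**2.3. The dual group.** Let $\hat T$ be a maximal torus of $\hat G$, $W$ the Weyl group, and $\Omega\subset X^*(\hat T)$ the set of the 56 weights. We use the following facts.

- $\Omega$ generates $X^*(\hat T)$, and differences of its elements lie in the root lattice.
- $(\nu,\nu)=3/2$ for $\nu\in\Omega$, and $(\nu,\nu')=\pm1/2$ if $\nu'\ne\pm\nu$.
- $W$ is the full isometry group of $X^*(\hat T)$. In particular $-1\in W$.

We view $\tilde T=\mathbb G_m\hat T$ inside the diagonal torus $D=\mathbb G_m^\Omega$. The character $\mathrm{sim}(cg)=c^2$ of $\tilde G$ has kernel $\hat G$. The half-sum of the positive roots of $G^*$ is $\delta$, so that $\max_\nu\langle\delta,\nu\rangle=27/2$.

**2.4. Weights.** A *weight* is a family $\lambda$ of dominant weights of $G^*$ indexed by the real places. It is *regular* if all its members are. The corresponding representation $V_\lambda$ is self-dual. An automorphic representation has weight $\lambda$ if its archimedean component is a discrete series with the infinitesimal character of $V_\lambda$.

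**2.5. Hecke algebras.** $\mathcal H_v$ is the spherical Hecke algebra of $G^*(F_v)$ over $\mathbb Z[q_v^{\pm1/2}]$. We identify its elements with class functions of $s\in\hat G$. They are invariant under $g\mapsto g^{-1}$, since $-1\in W$. For a representation $\xi$ of $\tilde G$, put
$$T_{\xi,v}=\operatorname{tr}\xi(q_v^{27/2}s),\qquad H_v^{\pm}(X)=\det(X-q_v^{\pm27/2}s)\in\mathcal H_v[X].$$

## 3. Local preliminaries

### 3.1. Stable pairs

Let $G_1,G_2$ be forms and $u$ a finite place of residue characteristic $p$. Two functions $f_i\in C_c^\infty(G_i(F_u))$ form a *stable pair* if:

- their strongly regular orbital integrals vanish off the elliptic set and are constant on stable classes;
- their stable orbital integrals agree up to a nonzero constant.

Such functions are stabilizing in the sense of Labesse [La1].

**Lemma 3.1.1.** *There is a stable pair with $f_1=\sum_i a_i\chi_i\mathbf 1_U$, where $U$ is a uniform open pro-$p$ subgroup, the $\chi_i$ are smooth characters of $U$, the sum is nonempty, and all $a_i>0$.*

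*Proof.* The Lie algebras $\mathfrak g_1,\mathfrak g_2$ have the same adjoint quotient. Choose in it a nonempty compact open set of regular elliptic classes, with inverse image $C_i\subset\mathfrak g_i(F_u)$. The group $G_i(F_u)$ acts properly on $C_i$ with compact quotient. So there is $\varphi_i\geq0$ in $C_c^\infty(C_i)$ with $\int\varphi_i(\mathrm{Ad}(g)Y)\,dg=1$ for all $Y\in C_i$.

An elliptic stable class with torus $T$ contains the same number of conjugacy classes in both algebras, namely the order of the image of $H^1(F_u,T_{\rm sc})$ in $H^1(F_u,T)$. Thus $(\varphi_1,\varphi_2)$ is a stable pair on the Lie algebras.

Take Fourier transforms with respect to the Killing forms and an additive character $\psi$. The constant terms of $\varphi_i$ along proper parabolic subalgebras vanish, so those of $\hat\varphi_i$ do too. Hence the non-elliptic regular orbital integrals of $\hat\varphi_i$ vanish.

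By Waldspurger's theorem, completed by Ngô, the Fourier transform commutes with endoscopic transfer up to a nonzero constant [Wa, §4.10]. The transfers of $\varphi_i$ to proper elliptic endoscopic algebras are zero, and its transfer to $\mathfrak g^*$ is independent of $i$. Therefore $(\hat\varphi_1,\hat\varphi_2)$ is again a stable pair.

Write $\varphi_1$ as a positive combination of characteristic functions of cosets $Y_i+L$ of a lattice $L$. Then $\hat\varphi_1$ is a positive combination of the functions $\psi(\langle Y_i,X\rangle)\mathbf 1_{L^\vee}(X)$. For large $n$ put $f_i(\exp X)=\hat\varphi_i(p^{-n}X)$, extended by zero. The exponential respects conjugacy and stable conjugacy near $0$, so this is a stable pair. For large $n$ the group $U=\exp(p^nL^\vee)$ is uniform. By the Campbell–Hausdorff formula, each $\exp X\mapsto\psi(p^{-n}\langle Y_i,X\rangle)$ is then a character of $U$. ∎

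### 3.2. Regular support

Let $I\subset G^*(F_w)$ be an Iwahori subgroup of volume 1. Let $a$ be the value at a uniformizer of a strictly dominant cocharacter, and put $e=\mathbf 1_{IaI}$.

**Lemma 3.2.1.** *The element $e$ is invertible in the Iwahori–Hecke algebra. For $m\geq1$, $e^m$ is supported on strongly regular elements.*

*Proof.* Invertibility and the equality $e^m=\mathbf 1_{Ia^mI}$ follow from the Iwahori–Matsumoto relations. If $g\in Ia^mI$, then $g^n\in Ia^{mn}I$ for all $n\geq1$. So the slope cocharacter of $g$, which records the valuations of its eigenvalues, is regular. The centralizer of $g$ centralizes this cocharacter and is therefore a maximal torus. ∎

### 3.3. A root of the Hecke polynomial

Let $\mu$ be a nontrivial minuscule cocharacter of $G^*$ over $F_v$, and $z$ its value at a uniformizer. Let $P=MN$ be one of the two parabolic subgroups whose Levi factor $M$ is the centralizer of $\mu$. Let $K_v$ be hyperspecial. The next lemma is due to Bültel.

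**Lemma 3.3.1.** *There is a sign $\varepsilon$, depending only on whether $z$ contracts or expands $N$, with the following property. If $H_v^\varepsilon=\sum a_iX^i$, then*
$$\sum_i\ \sum_{g\in G^*(F_v)/K_v}a_i(g)\,[z^ig]=0$$
*in the free module on $N(F_v)\backslash G^*(F_v)/K_v$.*

*Proof.* By the Iwasawa decomposition, $a\mapsto\sum_g a(g)[g]$ is the partial Satake homomorphism to the Hecke algebra of $M$, up to a twist by a square root of the modulus character. Normalize the Satake isomorphism of $M$ so that this map becomes the inclusion of Weyl invariants. Translation by the central element $z$ is then multiplication by $q_v^{\pm27/2}\mu(s)$, which is a root of $H_v^\pm$. ∎

## 4. Sorites on the 56 weights

### 4.1. Eigenvalues

**Lemma 4.1.1.** *An endomorphism of $X^*(\hat T)$ that maps $\Omega$ into itself belongs to $W$. So does a permutation of $\Omega$ that preserves $\tilde T\subset D$.*

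*Proof.* The 28 tensors $\nu\otimes\nu$ have a Gram matrix with $9/4$ on the diagonal and $1/4$ elsewhere. This matrix is invertible, so they form a basis of the 28-dimensional space $\mathrm{Sym}^2\mathbb R^7$. A linear map that preserves the length of every $\nu$ is therefore an isometry.

A permutation preserving $\tilde T$ also preserves the identity component $\hat T$ of the kernel of the determinant on $\tilde T$. The first assertion then applies. ∎

**Lemma 4.1.2.** *There is a nonzero $\Delta\in\mathbb Z[\hat T]^W$ such that, whenever $\Delta(s)\neq0$:*

1. *for $\nu\ne\nu'$, the ratio $\nu(s)/\nu'(s)$ is not a root of unity of order at most 56;*
2. *every $t\in\hat T$ whose eigenvalues are all eigenvalues of $s$ is $W$-conjugate to $s$.*

*Proof.* In (2), choose $\phi:\Omega\to\Omega$ with $\nu(t)=\phi(\nu)(s)$. If $\phi$ extends linearly, it lies in $W$ and we are done. Otherwise there is a relation $\sum n_\nu\nu=0$, depending only on $\phi$, with $\sum n_\nu\phi(\nu)\neq0$. This nontrivial character is trivial on $s$.

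So both assertions hold outside the kernels of finitely many nontrivial characters $\chi$. Take $\Delta=\prod(1-\chi)$, the product being over their $W$-orbits. ∎

We write $\Delta_v\in\mathcal H_v$ for the corresponding Hecke operator.

### 4.2. Generic weights

Consider a semisimple group of rank at most 7, a representation of it with exactly 56 distinct weights, and a labelling of these weights by $\Omega$. The image of a maximal torus in $D$, multiplied by the scalars, is a subtorus of dimension at most 8. Root strings have length at most 56, which bounds the highest weights. So these subtori form a finite set $\mathcal L$.

Call a weight $\lambda$ *generic* if it is regular and the vector
$$\big(\langle\lambda_\tau+\delta,\nu\rangle\big)_{\nu\in\Omega}\in X_*(D)_{\mathbb Q}$$
has distinct coordinates and lies in $X_*(T')_{\mathbb Q}$ for no $T'\in\mathcal L$ other than $\tilde T$. Such a $T'$ contains the scalars but does not contain $\tilde T$. Hence the non-generic weights lie in finitely many affine hyperplanes.

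### 4.3. Recognizing $\tilde G$

Let $S$ be a finite set of places containing those above $\ell$. By the theorems of Hermite and Chebotarev, there is a finite set $Q$, disjoint from $S$, whose Frobenius classes exhaust every quotient of $\Gamma_S$ of order at most $56!$.

**Proposition 4.3.1.** *Let $(s_v)_{v\notin S}$ be semisimple classes in $\hat G(\overline{\mathbb Q}_\ell)$, with $\Delta(s_v)\ne0$ for $v\in Q$. Let $Y$ be a continuous semisimple representation of $\Gamma_S$, of any finite dimension, such that:*

- *(a) for $v\notin S$, every eigenvalue of $\mathrm{Frob}_v$ on $Y$ is an eigenvalue of $q_v^{27/2}s_v$;*
- *(b) $Y$ is pure of weight 27 and Hodge–Tate above $\ell$;*
- *(c) for one embedding of $F$ and some generic $\lambda$, the Hodge–Tate weights include all the numbers $\frac{27}2+\langle\lambda_\tau+\delta,\nu\rangle$, $\nu\in\Omega$.*

*Then there is a continuous $\rho:\Gamma_S\to\tilde G(\overline{\mathbb Q}_\ell)$ such that $\rho(\mathrm{Frob}_v)^{\rm ss}$ is conjugate to $q_v^{27/2}s_v$ for all $v$ in a set of density one, and also for every $v\notin S$ with $\Delta(s_v)\neq0$.*

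*Proof.* Let $H\subset\mathrm{GL}(Y)$ be the Zariski closure of the image. It is reductive. Let $T_H$ be a maximal torus and $Z$ the connected centre of $H^\circ$.

*Step 1: the weights.* Consider the elements of $H$ whose eigenvalues all occur among those of a single element of $\tilde T$. They form a constructible set stable under conjugation. By (a) this set is dense, so it contains a dense open subset of $H$.

If $d\in H$ centralizes $T_H$, then some element of $dT_H$ centralizes $H^\circ$, so the conjugates of $dT_H$ are dense in $dH^\circ$. A general element of $dT_H$ therefore has the property above.

Taking $d=1$ shows that $T_H$ has at most 56 distinct weights on $Y$. By (c), the Hodge–Tate cocharacter takes 56 distinct values on them. So there are exactly 56, and (c) labels them by $\Omega$. This embeds $T_H$ in $D$. A general element of $T_H$ has 56 distinct eigenvalues, so $T_H\subset\theta(\tilde T)$ for some permutation $\theta$ of $\Omega$. In particular $\dim T_H\le8$.

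*Step 2: the centre.* Let $v\in Q$, and let $h\in H$ be the semisimple part of $\mathrm{Frob}_v$. By Steinberg's theorem, $h$ normalizes a maximal torus of $H^\circ$, and so permutes its 56 weight spaces. A cycle of length $m>1$ would give two eigenvalues whose ratio is a primitive $m$-th root of unity. This contradicts (a) and Lemma 4.1.2(1). Thus $h$ centralizes that torus, and in particular centralizes $Z$.

The group $\Gamma_S$ permutes the weight spaces $Y_j$ of $Z$, of which there are at most 56. By the choice of $Q$, it preserves each of them. Since $F$ is totally real, the Hodge–Tate character $\det Y_j$ is a power of the cyclotomic character times a character of finite order. By purity the exponent is $-27\dim Y_j/2$. It follows that $Z$ acts on all the $Y_j$ by the same nontrivial character. So $Z$ is the group of scalars.

Therefore $T_H\in\mathcal L$. Since $\lambda$ is generic, $T_H=\tilde T$.

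*Step 3: connectedness.* Let $d$ centralize $T_H$. It is semisimple, and a general element of $dT_H$ has at most 56 eigenvalues. So $d$ is a scalar on each weight space, that is, $d\in D$. As in Step 1, $d\tilde T\subset\theta(\tilde T)$ for some $\theta$, which forces $d\in\tilde T$.

Thus $T_H$ is its own centralizer, and $N_H(T_H)/T_H$ embeds in the permutation group of $\Omega$. In particular $|H/H^\circ|\le56!$. By Step 2, the Frobenius elements at $Q$ lie in $H^\circ$. Hence $H$ is connected.

*Step 4: the roots.* Let $\alpha$ be a root of $H$. Its reflection permutes $\Omega$ and preserves $\tilde T$. By Lemma 4.1.1 it is the reflection in a root $\beta$ of $\tilde G$. Write $\alpha=c\beta$ and $\alpha^\vee=c^{-1}\beta^\vee$, with $c>0$.

Choose $\nu$ with $\langle\nu,\beta^\vee\rangle=1$. Then $c^{-1}=\langle\nu,\alpha^\vee\rangle$ is an integer. Also $\nu-\alpha\in\Omega$, so $\alpha$ lies in the root lattice and $c$ is an integer. Thus $c=1$.

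The roots of $H$ therefore form a subsystem of $E_7$. It is closed because $E_7$ is simply laced. The corresponding connected subgroup of $\tilde G$ containing $\tilde T$ has the same root datum as $H$. We obtain an embedding $H\to\tilde G$ that is the identity on $\tilde T$. Let $\rho$ be the resulting representation of $\Gamma_S$. Each $\rho(\gamma)$ has the same set of eigenvalues as $\gamma$ on $Y$.

*Step 5: Frobenius elements.* Remove from $\tilde T$ the elements with a repeated eigenvalue and those lying in some $\theta(\tilde T)\ne\tilde T$. What remains is open and dense. As $H$ is connected, the Chebotarev theorem shows that $\rho(\mathrm{Frob}_v)^{\rm ss}$ is conjugate into this open set for $v$ in a set of density one.

For such $v$, (a) says that it differs from $q_v^{27/2}s_v$ by a permutation of the coordinates. This permutation preserves $\tilde T$, so it lies in $W$. This proves the first assertion.

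By continuity, $\mathrm{sim}\,\rho(\mathrm{Frob}_v)=q_v^{27}$ for every $v\notin S$. So $q_v^{-27/2}\rho(\mathrm{Frob}_v)\in\hat G$, and Lemma 4.1.2(2) gives the second assertion. ∎

## 5. The congruence relation

### 5.1. Integral models

Let $G'$ be a form that is of Hermitian type $E_{7(-25)}$ at $\tau$ and compact at the other real places. Put $\mathbf G=\mathrm{Res}_{F/\mathbb Q}G'$, with its Hodge cocharacter $\mu$. For a neat level $K$, the Shimura variety $\mathrm{Sh}_K$ is smooth of dimension 27 over the reflex field $\tau(F)\simeq F$. It is projective if $F\neq\mathbb Q$.

We quote the following results from [BST] and [MY, §§1.1–1.3]. They hold at every place $v$ whose residue characteristic $p$ is large enough.

- **(I1)** $\mathrm{Sh}_K$ has a smooth model $\mathcal S$ over $\mathcal O_v$, obtained by spreading out. It is the complement of a relative normal crossings divisor in a smooth projective scheme, and its canonical bundle is ample. The covers obtained by shrinking $K$ above $\ell$ extend to finite étale covers of $\mathcal S$.
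- **(I2)** The $p$-adic completion of $\mathcal S$ is formally étale over the stack of $(\mathbf G,\mu)$-apertures, compatibly with the tautological $\mathbf G(\mathbb Z_p)$-local system. It is smooth over each truncation of that stack, and its special fibre is smooth over the stack of $\mathbf G$-zips.
- **(I3)** A point of $\mathrm{Sh}_K$ over a complete discretely valued extension of $F_v$ with perfect residue field extends to $\mathcal S$ if and only if its $p$-adic Galois representation is crystalline.
- **(I4)** The $\mu$-ordinary locus of the special fibre is open and dense. Each of its closed points lifts to a special point.

By (I2), the special fibre carries an $F$-crystal with $\mathbf G$-structure. At each closed point, its isocrystal is the one attached by Fontaine to the Galois representation of any lift. Also by (I2), the Kodaira–Spencer map is an isomorphism, so the canonical bundle of the special fibre is pulled back from the stack of zips.

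Fix such a place $v\nmid\ell$, with $K$ hyperspecial above $p$, and let $k$ be an algebraic closure of its residue field. From now on $\mathcal S$ may be any of the covers in (I1).

### 5.2. Components of Hecke correspondences

For $b\in B(\mathbf G_{\mathbb Q_p},\mu)$, let $\mathcal S_b\subset\mathcal S_k$ be the Newton stratum, $n_b$ the Newton point, $\mathrm{def}(b)$ the defect, and $X_\mu(b)$ the affine Deligne–Lusztig variety. With $\delta$ now taken for $\mathbf G$, we have
$$\dim X_\mu(b)=\langle\delta,\mu-n_b\rangle-\tfrac12\mathrm{def}(b),\qquad \dim\mathcal S_b\le\dim X_\mu(b)+\langle2\delta,n_b\rangle .$$
The first formula is [Zh, Thm. 3.1]. The second follows from [He, Thm. 2.23], which gives the codimension of the class of $b$ in the double coset of $\mu(p)$. The smooth maps of (I2) carry this codimension to $\mathcal S_k$. Hence
$$\dim\mathcal S_b+\dim X_\mu(b)\le27-\mathrm{def}(b).\tag{1}$$

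Only the $\mu$-ordinary class has defect zero. Indeed, $\mu$ is supported at $v$, and $G'$ is split over $F_v$. A class of defect zero is therefore represented by the value at a uniformizer of an integral dominant cocharacter $\mu'\leq\mu$ of $G'_{F_v}$, with $\mu-\mu'$ in the coroot lattice. Since $\mu$ is minuscule, $\mu'=\mu$.

**Lemma 5.2.1.** *A complete irreducible subvariety $C\subset\mathcal S_b$ has dimension at most $\dim X_\mu(b)$.*

*Proof.* Let $y\in C(\kappa)$ be a geometric generic point. Its crystal is given by a point of $X_\mu(b)(\kappa)$. So the crystal is defined over an algebraically closed subfield $\kappa'\subset\kappa$ of transcendence degree at most $\dim X_\mu(b)$ over $k$. Let $C'$ be the closure of $y$ in $C_{\kappa'}$. It suffices to show that $C'$ is a point.

The Newton class is constant on $C'$. So the isocrystal is constant over the perfection of each strict henselization of $C'$ [FS, Thm. I.2.1]. The crystal then defines a map from that local scheme to $X_\mu(b)_{\kappa'}$. Isomorphisms between isocrystals defined over $\kappa'$ are themselves defined over $\kappa'$. The generic points therefore map to $\kappa'$-rational points, and the map is constant.

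Thus all geometric fibres of the crystal on $C'$ are isomorphic, and $C'$ lies in a single zip stratum. The automorphism group of a zip is an extension of a finite group by a unipotent group [PWZ]. So the canonical bundle of $\mathcal S_k$ is torsion on $C'$. It is also ample, and $C'$ is complete. Hence $C'$ is a point. ∎

Let $\mathcal Y\subset\mathcal S\times\mathcal S$ be the closure of a Hecke correspondence at $v$. By (I3) and the valuative criterion, both projections are proper. Closed points of $\mathcal Y_k$ lift to characteristic zero, so their two projections lie in the same Newton stratum.

**Lemma 5.2.2.** *The fibres of $\mathcal Y_k\to\mathcal S_k$ over $\mu$-ordinary points are finite. Every component of $\mathcal Y_k$ dominates a component of $\mathcal S_k$.*

*Proof.* By Lemma 5.2.1, the fibres over $\mathcal S_b$ have dimension at most $\dim X_\mu(b)$. This is zero for the $\mu$-ordinary class. Every component of $\mathcal Y_k$ has dimension 27, so by (1) it lies generically over that class. ∎

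### 5.3. Special points

Let $y\in\mathcal S(k)$ be $\mu$-ordinary. By (I4), choose a special point $\tilde y$ at infinite level that lifts it. The level structure of $\tilde y$ places its torus $T$ in $G'_{F_v}$. Let $\mu_y$ be its Hodge cocharacter.

The Newton point of a special point is the Galois average of its Hodge cocharacter. All conjugates of $\mu_y$ have the same length. Since $y$ is $\mu$-ordinary, the average over $\mathrm{Gal}(\bar F_v/F_v)$ has that length too. By strict convexity, $\mu_y$ is defined over $F_v$.

The reciprocity law now says that an arithmetic Frobenius at $v$ sends $\tilde y$ to $\tilde yz$, where $z$ is the value of $\mu_y^{\pm1}$ at a uniformizer. For $g\in G'(F_v)$, let $\beta(g)\in\mathcal S(k)$ be the reduction of $\tilde yg$. If $\mathrm{Fr}$ is the $q_v$-Frobenius morphism, then
$$\beta(zg)=\mathrm{Fr}(\beta(g)).\tag{2}$$
The Hodge–Tate filtration at $\tilde y$ is split by $\mu_y$. Let $N\subset G'_{F_v}$ be the unipotent radical of the parabolic subgroup that it defines.

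**Lemma 5.3.1.** *We have $\beta(ng)=\beta(g)$ for all $n\in N(F_v)$ and all $g$.*

*Proof.* Let $J$ be the group of $j\in G'(F_v)$ such that $\beta(jg)=\beta(g)$ for all $g$. By (2), $z$ normalizes $J$.

Take a polydisc $B$ over $\mathbb C_p$ around the image of $\tilde y$, inside the tube of $y$. Let $\Pi\subset K_v$ be the monodromy group at $\tilde y$ of the tower at $v$, restricted to $B$. For $j\in\Pi$, the points $\tilde y$ and $\tilde yj$ lie in the same connected component of the inverse image of $B$ at each finite level. At a deep enough level, translation by $g$ maps this component to the generic fibre of $\mathcal S$. By Lemma 5.2.2 the image lies in the tubes of finitely many points, and by connectedness it lies in one tube. Thus $\Pi\subset J$.

We now use the geometric Sen morphism of Rodríguez Camargo [RC]. It is functorial in the structure group, so over $B$ it takes values in $\mathrm{Lie}(\Pi)\otimes_{\mathbb Q_p}\mathbb C_p$. On any Shimura variety, its image at a point is the nilpotent radical of the Hodge–Tate parabolic. Therefore $\mathrm{Lie}(\Pi)\otimes_{\mathbb Q_p}\mathbb C_p$ contains $\mathrm{Lie}(N)\otimes_{F_v}\mathbb C_p$.

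A $\mathbb Q_p$-linear form vanishing on $\mathrm{Lie}(\Pi)$ is the trace of an $F_v$-linear form, and the latter must then vanish on $\mathrm{Lie}(N)$. So $\mathrm{Lie}(\Pi)\supset\mathrm{Lie}(N)$. Hence $J$ contains an open subgroup of $N(F_v)$. The conjugates of this subgroup by powers of $z$ exhaust $N(F_v)$. ∎

### 5.4. Cohomology

Let $\mathcal V_\lambda$ be the $\ell$-adic local system attached to $V_\lambda$.

**Proposition 5.4.1.** *For almost all $v$, independently of $\lambda$, the operator $H_v^+(\mathrm{Frob}_v)$ is nilpotent on $H^*_c(\mathrm{Sh}_{K,\bar F},\mathcal V_\lambda)$.*

*Proof.* Let $\varepsilon$ be the sign that Lemma 3.3.1 attaches to $(z,N)$. It depends only on the conventions for reciprocity and for the Hodge–Tate filtration, and not on $y$. Write $H_v^\varepsilon=\sum a_iX^i$. Let $[a_i]$ be the specialization to $\mathcal S_k\times\mathcal S_k$ of the cycle defining $a_i$, and put
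$$A=\sum_i(1\times\mathrm{Fr}^i)_*[a_i].$$
For a general $\mu$-ordinary $y$, the fibre of $[a_i]$ at $y$ is the reduction of the fibre at its lift. So by (2),
$$A(y)=\sum_i\sum_g a_i(g)\,[\beta(z^ig)].$$
This vanishes by Lemmas 5.3.1 and 3.3.1. By Lemma 5.2.2, every component of $A$ is generically finite over a component of $\mathcal S_k$. Distinct components have disjoint general fibres, so $A=0$.

By (I1), the generic and special fibres have the same cohomology, with or without compact supports. Our cycles are proper over both factors, so their action on $H_c^*$ commutes with specialization. Thus $H_v^\varepsilon(\mathrm{Frob}_v)$ kills $H_c^*$ with constant $\ell$-power torsion coefficients, at every level above $\ell$. The Hochschild–Serre spectral sequence shows that its $(i+1)$-th power kills $H^i_c(\mathrm{Sh}_{K,\bar F},\mathcal V_\lambda)$.

It remains to determine $\varepsilon$. With constant coefficients, $H_c^{54}$ has a quotient on which Frobenius acts by $q_v^{27}$ and $\mathcal H_v$ acts as on the trivial representation. The roots of $H_v^\varepsilon$ there are $q_v^{27\varepsilon/2+\langle\delta,\nu\rangle}$. Hence $\varepsilon=+$. ∎

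Let $S$ be a finite set of places containing all those excluded so far.

**Proposition 5.4.2.** *Let $\lambda$ be generic and let $(s_v)_{v\notin S}$ be a family of Satake parameters. Suppose that every discrete series of $G'(F\otimes\mathbb R)$ of weight $\lambda$ is the archimedean component of a cuspidal representation with $K$-fixed vectors and these parameters. Then there is a representation $Y$ of $\Gamma_S$ satisfying (a), (b) and (c) of Proposition 4.3.1.*

*Proof.* Take the eigenspace for $(s_v)$ in the image of $H_c^{27}\to H^{27}$, with coefficients in $\mathcal V_\lambda$, and let $Y$ be its semisimplification. Property (a) is Proposition 5.4.1.

By Borel density and (I1), $\mathcal V_\lambda$ is irreducible on each component of $\mathcal S_k$. Its determinant is trivial, so it is pure of weight 0 by L. Lafforgue's theorem [LL, Prop. VII.7; De, §1]. By Deligne's theorem on weights, $Y$ is pure of weight 27.

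For any Shimura variety, this cohomology is de Rham above $\ell$. Its Hodge–Tate decomposition is given, Hecke-equivariantly, by the interior coherent cohomology of the terms of the dual BGG complex ([DLLZ], [LLZ, §6]). At the embedding $\tau$, these terms are indexed by $\nu\in\Omega$ and have weights $\frac{27}2+\langle\lambda_\tau+\delta,\nu\rangle$. Each term receives a contribution from a discrete series of weight $\lambda$, and cuspidal classes inject into interior coherent cohomology [Ha2]. By hypothesis, all 56 weights therefore occur in $Y$. ∎

## 6. Change of inner form and of weight

### 6.1. Transfer

Let $G_1,G_2$ be forms identified at the finite places other than $u$, and let $(f_1,f_2)$ be a stable pair at $u$. Let $K^u=\prod_{v\ne u}K_v$ be a level, and $w\ne u$ a place where it is hyperspecial. Choose an Iwahori subgroup $I\subset K_w$. Let $S$ be a finite set containing $u$, $w$ and the places where $K^u$ is not hyperspecial.

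**Proposition 6.1.1.** *Let $\lambda$ be regular. Suppose that $\operatorname{tr}\pi_u(f_1)\geq0$ for all discrete automorphic representations $\pi$ of $G_1$ of weight $\lambda$. Fix one such $\pi$ with positive trace and with $K^u$-fixed vectors.*

*Then every discrete series of $G_2(F\otimes\mathbb R)$ of weight $\lambda$ is the archimedean component of a cuspidal $\pi'$ that has $K^{u,w}I$-fixed vectors, satisfies $\operatorname{tr}\pi'_u(f_2)\neq0$, and has $s_v(\pi')=s_v(\pi)$ for $v\notin S$.*

*Proof.* Define a test function $\Phi_i$ on $G_i(\mathbb A_F)$ by taking:

- at infinity, a pseudo-coefficient of $\pi_\infty$ if $i=1$, and of the chosen discrete series if $i=2$;
- $f_i$ at $u$, and the function $e^m$ of §3.2 at $w$;
- $\mathbf 1_{K_v}$ at the other places of $S$;
- the same arbitrary spherical function outside $S$.

Since $\lambda$ is regular, every irreducible unitary representation with the infinitesimal character of $V_\lambda$ is a discrete series [SR]. So each pseudo-coefficient isolates one unitary representation. The two have the same stable orbital integrals up to a nonzero constant. These vanish off the elliptic set and are given on it by the character of $V_\lambda$.

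The trace of $\Phi_i$ on the discrete spectrum is the sum of the strongly regular elliptic terms of the trace formula. For anisotropic $G_i$ this follows from Lemma 3.2.1. In general we also use Arthur's simple trace formula [Ar, §7], since $\Phi_i$ is cuspidal at two places.

By the pre-stabilization of Langlands and Kottwitz ([Ko1, §9], [La2]), this sum is a nonzero constant times
$$\sum_{\gamma}\ \sum_{\kappa}O^\kappa_\gamma(\Phi_i).$$
Here $\gamma$ runs over the strongly regular elliptic stable classes of $G^*(F)$. If $T_\gamma$ is the centralizer, $\kappa$ runs over $\hat T_\gamma^{\mathrm{Gal}(\bar F/F)}/Z(\hat G)$.

Only classes that are elliptic at $u$ contribute. For these, $\hat T_\gamma^{\mathrm{Gal}(\bar F_u/F_u)}$ is finite, so every $\kappa\ne1$ remains nontrivial at $u$. Its term vanishes, because the orbital integrals of $f_i$ are constant on stable classes. The terms with $\kappa=1$ agree for $i=1,2$ up to a nonzero constant. Hence so do the two traces.

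Finitely many representations contribute to each side. By linear independence of characters, we may keep only those with parameters $s_v(\pi)$ outside $S$. The side of $G_1$ is then a nonempty sum $\sum c_j\alpha_j^m$, with $c_j>0$ by hypothesis and $\alpha_j\neq0$ by Lemma 3.2.1. It is nonzero for some $m\geq1$. This gives a discrete $\pi'$, which is cuspidal by Wallach's theorem because $\pi'_\infty$ is tempered. ∎

### 6.2. The completed Hecke algebra

We return to $G$. Fix a level $K^\ell$ away from $\ell$, a uniform open subgroup $K_\ell\subset G(F\otimes\mathbb Q_\ell)$, and a smooth character $\chi$ of $K_\ell$. Let $S$ be a finite set containing the places above $\ell$ and those where $K^\ell$ is not hyperspecial.

Let $E/\mathbb Q_\ell$ be a finite extension, with ring of integers $\mathcal O$, that splits $\mathrm{Res}_{F/\mathbb Q}G$ and contains the values of $\chi$ and all the $q_v^{1/2}$. The set
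$$X=G(F)\backslash G(\mathbb A_{F,f})/K^\ell$$
is a finite union of $K_\ell$-orbits. The stabilizers are finite, hence trivial. Thus $C(X,E)\simeq C(K_\ell,E)^h$ for some $h$.

Put $K_n=K_\ell^{\ell^n}$. Let $\mathbb T$ be the inverse limit of the images of $\bigotimes_{v\notin S}(\mathcal H_v\otimes\mathcal O)$ acting on the modules $C(X/K_n,\mathcal O/\ell^m)$. It is a profinite commutative $\mathcal O$-algebra acting faithfully on $C(X,E)$.

The $K_\ell$-homomorphisms $V_\lambda\otimes\chi\to C(X,E)$ are the automorphic forms of weight $\lambda$, level $K^\ell$ and type $\chi$ [Gr]. They form a finite-dimensional space on which $\mathbb T$ acts semisimply. The same holds with $K_\ell$ replaced by a smaller group. So every automorphic $\pi$ with $K^\ell$-fixed vectors defines a continuous character $x_\pi:\mathbb T\to\overline{\mathbb Q}_\ell$.

Let $\mathcal X$ be the set of those $x_\pi$ for which $\pi$ has generic weight and has a nonzero $K^\ell$-fixed vector of type $\chi$.

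**Lemma 6.2.1.** *An element $t\in\mathbb T$ killed by every $x\in\mathcal X$ is zero.*

*Proof.* The operator $t$ is $K_\ell$-equivariant, so it is given by a matrix of measures on $K_\ell$. Let $m$ be one of them, multiplied by $\chi$. By hypothesis, $m$ acts as zero on $V_\lambda$ for every generic $\lambda$.

By §4.2 and the Harish-Chandra isomorphism, some nonzero element $\zeta$ of the centre of the enveloping algebra kills all the other $V_\lambda$. The locally analytic distribution $\zeta*m$ therefore kills all polynomial functions. These are dense in the locally analytic functions, so $\zeta*m=0$. The distribution algebra of a uniform group is a domain [ST, Thm. 4.5]. Hence $m=0$. ∎

**Lemma 6.2.2.** *For $v\notin S$, $\Delta_v$ is not a zero divisor in $\mathbb T$.*

*Proof.* The dual of $C(X,\mathcal O)$ is $\Lambda^h$, where $\Lambda=\mathcal O[[K_\ell]]$ is a noetherian domain. Suppose that $t\Delta_v=0$ with $t\neq0$. Then the cokernel of $\Delta_v$ on $\Lambda^h$ surjects onto the image of $t$, so it has positive rank $r$. By Harris's theorem on coinvariants [Ha1], the kernel of $\Delta_v$ on $C(X/K_n,E)$ has dimension $(r+o(1))[K_\ell:K_n]$.

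On the other hand, $G(F)$ is discrete in $G(\mathbb A_{F,f})$, and the normal subgroups $K_n$ have trivial intersection. So for fixed $a\in\mathcal H_v$ and large $n$, only the identity contributes to the trace of $a$ on $C(X/K_n,\mathbb C)$. That trace is $a(1)\,|X/K_n|$.

By the Stone–Weierstrass theorem, the normalized counting measures of the Satake parameters converge to the spherical Plancherel measure. This measure has a density on the compact torus, so it gives no mass to the closed set $\Delta=0$. The kernel of $\Delta_v$ thus has dimension $o([K_\ell:K_n])$, a contradiction. ∎

## 7. Automorphic representations and Galois representations

### 7.1. Proof of Theorem 1

**7.1.1. Choices.** Choose a place $u\mid\ell$ and a form $G'$ as in §5.1 that agrees with $G$ at the finite places other than $u$. Let $(f_1,f_2)$, $U$ and the $\chi_i$ be given by Lemma 3.1.1 for $(G,G')$.

Choose a neat level $K^\ell$ for which $\pi$ has fixed vectors, and a place $w\nmid\ell$ where it is hyperspecial. Take $K_\ell=U\times U^u$, with $U^u$ uniform at the other places above $\ell$. Let $\chi$ be $\chi_1^{-1}$ on $U$ and trivial on $U^u$.

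Let $K'_u$ be a compact open subgroup under which $f_2$ is bi-invariant. Choose $S$ large enough for §6, and for §5 at the level $K'_uU^uK^{\ell,w}I$. Finally choose $Q$ as in §4.3.

We attach a Galois representation to every continuous $\mathcal O$-algebra homomorphism $x_0:\mathbb T\to\overline{\mathbb Q}_\ell$. The theorem is the case $x_0=x_\pi$.

**7.1.2. A dense family.** Let $\mathcal X'$ be the set of $x\in\mathcal X$ with $x(\Delta_v)\neq0$ for all $v\in Q$. By Lemmas 6.2.1 and 6.2.2, the map
$$\mathbb T\longrightarrow R=\prod_{x\in\mathcal X'}\overline{\mathbb Q}_\ell$$
is injective. Since $\mathbb T$ is compact, it is a closed embedding.

The function $f_1$ is a positive combination of projectors. Its trace is nonnegative on every admissible representation, and positive on those containing $\chi|_U$. So for each $x\in\mathcal X'$ we may apply Propositions 6.1.1, 5.4.2 and 4.3.1 in turn. We obtain a continuous $\rho_x:\Gamma_S\to\tilde G(\overline{\mathbb Q}_\ell)$ such that
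$$\operatorname{tr}\xi(\rho_x(\mathrm{Frob}_v))=x(T_{\xi,v})\quad\text{for all }\xi.\tag{3}$$
This holds for $v$ in a set of density one depending on $x$, and also whenever $v\notin S$ and $x(\Delta_v)\neq0$.

**7.1.3. Interpolation of characters.** For $\gamma\in\Gamma_S$, put
$$\Theta_\xi(\gamma)=\big(\operatorname{tr}\xi(\rho_x(\gamma))\big)_x\in R.$$
For any finite set of $x$, the places at which (3) holds for all of them have density one. Their Frobenius elements are therefore dense in $\Gamma_S$. So $\Theta_\xi(\gamma)$ lies in the closure of $\mathbb T$ in $R$, which is $\mathbb T$. Thus $\Theta_\xi:\Gamma_S\to\mathbb T$ is a continuous function.

For every $v\notin S$, (3) shows that $\Delta_v$ kills $\Theta_\xi(\mathrm{Frob}_v)-T_{\xi,v}$. By Lemma 6.2.2,
$$\Theta_\xi(\mathrm{Frob}_v)=T_{\xi,v}\qquad(v\notin S).\tag{4}$$

**7.1.4. Specialization.** Let $A\subset R$ be the $\mathbb T[1/\ell]$-algebra generated by the elements
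$$\big(f(\rho_x(\gamma_1),\dots,\rho_x(\gamma_n))\big)_x,\qquad n\ge1,\quad f\in E[\tilde G^n]^{\tilde G},\quad\gamma_i\in\Gamma_S.$$
By Vinberg's theorem [Vi], $E[\tilde G^n]^{\tilde G}$ is finite over the image of $E[\mathrm{GL}_{56}^n]^{\mathrm{GL}_{56}}$. The latter is generated by traces of words in the matrices and their inverses. By 7.1.3 these traces take values in $\mathbb T$. So $A$ is integral over $\mathbb T[1/\ell]$, and $x_0$ extends to a homomorphism $A\to\overline{\mathbb Q}_\ell$.

Composing with this extension gives a $\tilde G$-pseudocharacter of the abstract group $\Gamma_S$. By V. Lafforgue's theorem [BHKT, Thm. 4.5], it comes from a semisimple homomorphism $\rho:\Gamma_S\to\tilde G(\overline{\mathbb Q}_\ell)$. In particular $\operatorname{tr}\xi\circ\rho=x_0\circ\Theta_\xi$ for all $\xi$.

As a 56-dimensional representation, $\rho$ is semisimple with continuous trace, so it is continuous. Characters of representations separate the semisimple conjugacy classes of $\tilde G$. So (4) gives the required class of $\rho(\mathrm{Frob}_v)^{\rm ss}$ for every $v\notin S$. ∎

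### 7.2. Proof of Corollary 2

We may assume that $G_1$ is not compact at infinity. Let $u$ be a Steinberg place, and let $G$ be a form that is compact at infinity and agrees with $G_1$ at the other finite places.

Kottwitz's Euler–Poincaré functions at $u$ form a stable pair. Their trace vanishes on all irreducible unitary representations except the trivial and Steinberg representations, and it is $\pm1$ on the latter [Ko2, §2]. By strong approximation, an infinite-dimensional discrete automorphic representation is not trivial at $u$. After a change of sign, the hypothesis of Proposition 6.1.1 is therefore satisfied. Transfer to $G$ and apply Theorem 1. ∎

### 7.3. Proof of Corollary 3

Extend the seven fundamental representations of $\hat G$ to representations $\xi$ of $\tilde G$. The operators $T_{\xi,v}$ generate $\mathcal H_v$.

By continuity, there is an open normal subgroup of the Galois group on which the cyclotomic character is congruent to 1, and each $\operatorname{tr}\xi\circ\rho_\pi$ is congruent to $\dim\xi$, modulo $\ell^n$. The places whose Frobenius lies in this subgroup have positive density.

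For almost all of them, $T_{\xi,v}$ acts on $\pi_v$ by a scalar congruent to $\dim\xi$. On the trivial representation it acts by a sum of $\dim\xi$ integral powers of $q_v$, which is also congruent to $\dim\xi$. ∎

## References

[Ar] J. Arthur, *The invariant trace formula II*, J. Amer. Math. Soc. 1 (1988).

[BG] J. Bellaïche, P. Graftieaux, *Augmentation du niveau pour U(3)*, Amer. J. Math. 128 (2006).

[BHKT] G. Böckle, M. Harris, C. Khare, J. Thorne, *Ĝ-local systems on smooth projective curves are potentially automorphic*, Acta Math. 223 (2019).

[BST] B. Bakker, A. Shankar, J. Tsimerman, *Integral canonical models of exceptional Shimura varieties*, arXiv:2405.12392.

[Bü] O. Bültel, *The congruence relation in the non-PEL case*, J. reine angew. Math. 544 (2002).

[BuG] K. Buzzard, T. Gee, *The conjectural connections between automorphic representations and Galois representations*, LMS Lecture Notes 414 (2014).

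[BW] O. Bültel, T. Wedhorn, *Congruence relations for Shimura varieties associated to some unitary groups*, J. Inst. Math. Jussieu 5 (2006).

[De] P. Deligne, *Finitude de l'extension de Q engendrée par des traces de Frobenius, en caractéristique finie*, Mosc. Math. J. 12 (2012).

[DLLZ] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic Riemann–Hilbert correspondences for rigid varieties*, J. Amer. Math. Soc. 36 (2023).

[EP] M. Emerton, V. Paškūnas, *On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras*, J. Éc. polytech. Math. 7 (2020).

[FiS] J. Fintzen, S. W. Shin, *Congruences of algebraic automorphic forms and supercuspidal representations*, with appendices by R. Beuzart-Plessis and V. Paškūnas, Camb. J. Math. 9 (2021).

[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

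[Gr] B. Gross, *Algebraic modular forms*, Israel J. Math. 113 (1999).

[Ha1] M. Harris, *p-adic representations arising from descent on abelian varieties*, Compositio Math. 39 (1979); correction, 121 (2000).

[Ha2] M. Harris, *Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes*, J. Differential Geom. 32 (1990).

[He] X. He, *Hecke algebras and p-adic groups*, Current Developments in Mathematics 2015.

[Ko1] R. Kottwitz, *Stable trace formula: elliptic singular terms*, Math. Ann. 275 (1986).

[Ko2] R. Kottwitz, *Tamagawa numbers*, Ann. of Math. 127 (1988).

[KS] A. Kret, S. W. Shin, *Galois representations for general symplectic groups*, J. Eur. Math. Soc. 25 (2023).

[La1] J.-P. Labesse, *Cohomologie, stabilisation et changement de base*, Astérisque 257 (1999).

[La2] J.-P. Labesse, *Stable twisted trace formula: elliptic terms*, J. Inst. Math. Jussieu 3 (2004).

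[Le] S. Y. Lee, *Eichler–Shimura relations for Shimura varieties of Hodge type*, arXiv:2006.11745.

[LL] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).

[LLZ] K.-W. Lan, R. Liu, X. Zhu, *De Rham comparison and Poincaré duality for rigid varieties*, arXiv:1912.13030.

[MY] K. Madapusi, A. Youcis, *On canonicity for integral models of Shimura varieties with hyperspecial level*, arXiv:2604.06442.

[Ne] J. Nekovář, *Eichler–Shimura relations and semisimplicity of étale cohomology of quaternionic Shimura varieties*, Ann. Sci. ENS 51 (2018).

[PWZ] R. Pink, T. Wedhorn, P. Ziegler, *F-zips with additional structure*, Pacific J. Math. 274 (2015).

[RC] J. E. Rodríguez Camargo, *Geometric Sen theory over rigid spaces*, arXiv:2205.02016, and *Locally analytic completed cohomology*, arXiv:2209.01057.

[SR] S. Salamanca-Riba, *On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case*, Duke Math. J. 96 (1999).

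[ST] P. Schneider, J. Teitelbaum, *Algebras of p-adic distributions and admissible representations*, Invent. Math. 153 (2003).

[Ta] R. Taylor, *On Galois representations associated to Hilbert modular forms*, Invent. Math. 98 (1989).

[Vi] E. Vinberg, *On invariants of a set of matrices*, J. Lie Theory 6 (1996).

[Wa] J.-L. Waldspurger, *Stabilisation de la formule des traces tordue I*, arXiv:1401.4569.

[Yu] Z. Yun, *Motives with exceptional Galois groups and the inverse Galois problem*, Invent. Math. 196 (2014).

[Zh] X. Zhu, *Affine Grassmannians and the geometric Satake in mixed characteristic*, Ann. of Math. 185 (2017).
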